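# The triple correlation of αn² mod 1 at the scale of the mean spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triple correlation of αn² mod 1, n ≤ N, at the scale of the mean spacing 1/N, converges in L¹(dα) to the Poisson limit. For almost every α it converges to this limit outside a very sparse set of N, and its lower limit over all N is Poissonian. Previous results for almost every α required scales longer than the mean spacing by a factor N^{1/4+ε}.

## 1. Introduction

Kurlberg and Rudnick [KR] proved that the squares modulo a highly composite square-free q have Poisson spacings. Their motivation was the sequence αn² mod 1, together with its rational model bn² mod q, n ≤ N, where N is a small power of q. Rudnick and Sarnak [RS] conjectured that αn² mod 1 has Poisson statistics for almost every α. This is the Berry–Tabor conjecture for the boxed oscillator.

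Let $\mathcal X_N$ be the set of ordered triples of distinct integers in $[1,N]$, and put
$$A(x)=(x_1^2-x_2^2,\ x_2^2-x_3^2).$$
A *test function* is a compactly supported, Riemann integrable $f:\mathbb R^2\to\mathbb R$. For $1\le L\le N$ define
$$R_N(f,\alpha;L)=\frac1{NL^2}\sum_{x\in\mathcal X_N}\sum_{v\in\mathbb Z^2}f\Big(\frac NL\big(\alpha A(x)-v\big)\Big).$$
The triple correlation is $R_N(f,\alpha)=R_N(f,\alpha;1)$. The Poisson prediction for its limit is $\int f$.

### Previous results

- Rudnick and Sarnak [RS] proved that the pair correlation is Poissonian for almost every α. They also observed that their variance method fails for the triple correlation, whose variance is unbounded.
- Rudnick, Sarnak and Zaharescu [RSZ] obtained all correlations along a subsequence of N for certain very well approximable α. These α form a null set.
- Technau and Walker [TW] proved that $R_N(f,\alpha;L)\to\int f$ for almost every α when $N^{1/4+\varepsilon}<L<N^{1-\varepsilon}$. Lutsko [Lu] reached the same threshold for all Diophantine α.
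- Lutsko, Rome and Technau [LRT] proved that $\alpha n^d$ has Poissonian ℓ-point correlation for almost every α when $d>(2\ell)^{4\ell}$. For ℓ = 3 this requires $d>6^{12}$.

### New results

**Theorem 1.** (a) For every test function f,
$$\int_0^1\Big|R_N(f,\alpha)-\int f\Big|\,d\alpha\longrightarrow0 .$$
For smooth f this integral is $O_f(\log\log N/\log N)$.

For almost every α, the following hold simultaneously for all test functions f and all ε > 0.

(b) $R_N(f,\alpha)\to\int f$ as $N\to\infty$ outside a set $\mathcal E_\alpha\subset\mathbb N$. The set $\mathcal E_\alpha$ is independent of f and meets only $O_{\alpha,\varepsilon}((\log J)^{1+\varepsilon})$ of the intervals $[2^j,2^{j+1})$ with $j\le J$. In particular it has logarithmic density zero.

(c) If $f\ge0$, then $\liminf_{N\to\infty}R_N(f,\alpha)=\int f$, where N runs over all integers.

(d) $R_N(f,\alpha;L)\to\int f$ as $N\to\infty$ through all integers, uniformly for $(\log\log N)^{1+\varepsilon}\le L\le N$.

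**Corollary 2 (no level repulsion).** Let $G_N(s)$ be the proportion of gaps between the points $\alpha n^2\bmod 1$, $n\le N$, that have length at most $s/N$. For almost every α and every $s>0$, as $N\to\infty$ outside $\mathcal E_\alpha$,
$$s-s^2/2-o(1)\le G_N(s)\le s+o(1).$$

**Corollary 3 (quadratic residues in short ranges).** For every test function f,
$$\sup_{q\ge N^3}\ \frac1q\sum_{b\bmod q}\Big|R_N(f,b/q)-\int f\Big|\longrightarrow0\qquad(N\to\infty).$$

**Corollary 4 (subsets).** Let $S_N\subset\{1,\dots,N\}$ be any sets with $|S_N|=N^{1-o(1)}$, for example the primes. The triple correlation of $\{\alpha n^2:n\in S_N\}$, at its own mean spacing $1/|S_N|$, converges in $L^1(d\alpha)$ to the Poisson limit.

We do not prove that $\mathcal E_\alpha$ can be taken empty. That would follow from a further saving of $(\log\log N)^{1+\varepsilon}$ in (12) below. We also do not treat correlations of order four or more, so the conjecture on the gap distribution remains open.

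### Method

To each term $(x,v)$ we attach the integer $t=\det(a,v)$, where a is the primitive part of $A(x)$. The terms with $t=0$, and those with a unusually short, are removed by a first moment bound. The Fourier coefficients in α of the rest are weighted sums
$$\sum_t\sum_x e(ht\xi_x),$$
for certain points $\xi_x$ attached to the triples. When $L=1$, Cauchy's inequality in t and the large sieve essentially show that the variance is bounded, but not that it is small.

To gain more, we factor $t=mr$ with m small and keep m inside the square. This is the bilinear device of Vinogradov, Daboussi and Kátai (see [Ka]). A near coincidence $m\xi_x\approx m'\xi_y$ then forces a linear relation with small coefficients between $A(x)$ and $A(y)$. We show that such relations are rare using Heath-Brown's square sieve [HB]. The idea of sieving one quadric for square values of a second polynomial appears in [IM].

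## 2. Notation and standard facts

We write $e(y)=e^{2\pi iy}$, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the distance to the nearest integer. For a function B on $[0,1]$, put $\operatorname{Var}B=\int_0^1|B-\int_0^1B|^2$. Throughout, N is large, and implied constants may depend on ε and f. Fix
$$\kappa=1/300,\qquad z=\lfloor N^\kappa\rfloor .$$
A positive integer is *rough* if it has no prime factor $\le z$. In particular 1 is rough.

Besides the divisor bound, we use the following facts.

**(F1)** If $b,c,n$ are nonzero integers of size $N^{O(1)}$, then $bu^2+cw^2=n$ has $O(N^\varepsilon)$ solutions with $1\le u,w\le N$ [VW, Lemma 3.5].

**(F2)** The number of rough integers up to y is $O(1+y/\log z)$. This is the standard upper bound sieve estimate.

**(F3)** We have $\sum_{k\bmod s}e((ck^2+jk)/s)\ll(s\gcd(c,s))^{1/2}$. If p is an odd prime and a quartic $F\in\mathbb F_p[X]$ has a simple root in $\overline{\mathbb F}_p$, then $|\sum_{k\bmod p}(F(k)/p)|\le3\sqrt p$ (Weil). See [IK].

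**(F4)** For finitely many real $\theta_j$, coefficients $|\gamma_j|\le1$ and $Z\ge1$,
$$\sum_{n\in\mathbb Z}\Big(1+\frac{n^2}{Z^2}\Big)^{-2}\Big|\sum_j\gamma_je(n\theta_j)\Big|^2\ll Z\,\#\{(j,k):\|\theta_j-\theta_k\|\le1/Z\}.$$

To prove (F4), let $Z'\ge Z$ and majorize the range $|n|\le Z'$ by a constant multiple of $\big(\sin(\pi n/2Z')/(\pi n/2Z')\big)^2$. By Poisson summation, the unweighted sum over this range is $O(Z')$ times the number of pairs on the right. Now sum over $Z'=2^iZ$ with weights $2^{-4i}$.

## 3. Triples with a short primitive part

For $x\in\mathcal X_N$ write $A(x)=g(x)a(x)$, with $g(x)\ge1$ and $a(x)=(a_1,a_2)\in\mathbb Z^2$ primitive. The numbers $a_1$, $a_2$, $a_1+a_2$ are nonzero, and $|A(x)|<2N^2$. Let $n(Y)=\#\{x\in\mathcal X_N:|a(x)|\le Y\}$.

**Lemma 5.**

(i) For $g\le N$, at most $O(N^3g^{-5/4})$ triples have $g(x)=g$.

(ii) $n(N^{2-\kappa})\ll N^{3-\kappa/4}$.

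(iii) $\sum_{x\in\mathcal X_N}|a(x)|^{-1}\ll N^{11/6+\varepsilon}$.

*Proof.* A residue modulo g has $O(g^{1/2+\varepsilon})$ square roots, as one checks on prime powers. The congruence $(x_1-x_2)(x_1+x_2)\equiv0 \pmod g$ has at most $2\sum_{w\bmod g}\gcd(w,g)\ll g^{1+\varepsilon}$ solutions. Hence $x_1^2\equiv x_2^2\equiv x_3^2$ has $O(g^{3/2+\varepsilon})$ solutions modulo g. This proves (i).

Next we count triples with $g(x)>G\ge1$. Choose $x_1,x_2$, and then g as a divisor of $x_1^2-x_2^2$. Since $g\mid x_3^2-x_2^2$, the number of choices for $x_3$ is
$$\ll\min\big((N/g+1)g^{1/2+\varepsilon},\ N^2/g+1\big)\ll N^\varepsilon(NG^{-1/2}+N^{2/3}).$$
Here we use the first bound for $g\le N^{4/3}$ and the second otherwise.

For $Z\ge1$ there are $O(N^\varepsilon Z^{3/2})$ triples with $|A(x)|\le Z$. Indeed, the divisor bound leaves $O(N^\varepsilon Z)$ pairs $(x_1,x_2)$, and then there are $O(Z^{1/2})$ choices for $x_3$.

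If $|a(x)|\le Y$, then $g(x)>G$ or $|A(x)|\le YG$. For $1\le Y\le N^2$, the choice $G=(N^2/Y)^{3/4}$ gives
$$n(Y)\ll N^\varepsilon\big(N^{9/4}Y^{3/8}+N^{8/3}\big).\tag{1}$$
This bound is trivial for $Y>N^2$. It proves (ii).

Finally, $a_2x_1^2+a_1x_3^2=(a_1+a_2)x_2^2$. Fixing a and $x_2$ and applying (F1) gives $n(Y)\ll N^{1+\varepsilon}Y^2$. Use this for $Y\le N^{5/6}$, and use (1) for larger Y. In both ranges $n(Y)/Y\ll N^{11/6+\varepsilon}$. Dyadic summation proves (iii). ∎

## 4. Linear relations between difference vectors

Call two triples *similar* if one is proportional to a permutation of the other. We regard $A(x)$ as a column vector.

**Lemma 6.** Let d be an integer with $1\le d\le K\le N$. Let G be a nonsingular $2\times2$ integer matrix with entries at most K in absolute value. The number of dissimilar pairs $x,y\in\mathcal X_N$ with
$$GA(x)=dA(y)$$
is $O(K^3N^{3-1/14+\varepsilon})$.

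*Proof.* The equation gives
$$d(y_i^2-y_j^2)=Q_{ij}(x),$$
where each $Q_{ij}$ is a diagonal integral quadratic form whose coefficients are $O(K)$ and sum to zero. We have $Q_{12}+Q_{23}+Q_{31}=0$. Any two of these three forms are linearly independent, because G is nonsingular.

**Case 1: each of the three forms has a zero coefficient.** Each is then a nonzero multiple of some $x_k^2-x_l^2$, and the three pairs $\{k,l\}$ are different. Permute the coordinates of x so that $Q_{ij}$ is a multiple of $x_i^2-x_j^2$. Since the forms sum to zero, the three multipliers are equal, say to c.

Thus $n=dy_i^2-cx_i^2$ is independent of i. If $n=0$, the triples are similar. Otherwise choose $x_1,y_1$ and apply (F1) for $i=2,3$. This gives $O(N^{2+\varepsilon})$ pairs.

**Case 2: some form has no zero coefficient.** After relabelling y we may assume that
$$Q=Q_{13}=\sum c_ix_i^2,\qquad c_1c_2c_3\ne0.$$
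Write $Q'=Q_{23}=\sum c_i'x_i^2$. The two coefficient vectors are independent and each has sum zero, so $\Delta=c_1'c_2-c_1c_2'\neq0$.

Fix $u=y_1-y_3$, so that $0<|u|<N$, and put $q=d|u|$. Since $Q(x)=du(u+2y_3)$, we have $q\mid Q(x)$, and x and u determine y. Moreover
$$F(x):=(Q(x)-du^2)^2+4du^2Q'(x)=(2duy_2)^2$$
is a nonzero square. It therefore suffices to bound $\sum_u\mathcal N_u$, where $\mathcal N_u$ counts the $x\in[1,N]^3$ such that $q\mid Q(x)$ and $F(x)$ is a nonzero square.

*Step 1: distribution in residue classes.* Let $\gcd(r,q)=1$ and $w\in(\mathbb Z/r\mathbb Z)^3$. The number of $x\in[1,N]^3$ with $x\equiv w\pmod r$ and $q\mid Q(x)$ equals
$$\frac1q\sum_{s\mid q}\ \sum_{\substack{b\bmod s\\(b,s)=1}}\ \prod_{i=1}^3\ \sum_{\substack{1\le x_i\le N\\x_i\equiv w_i\ (r)}}e(bc_ix_i^2/s).$$
Put $S(c,s)=\sum_{k\bmod s}e(ck^2/s)$. By completion and (F3), the innermost sum is
$$\frac N{rs}S(bc_i,s)+O\big((Ks)^{1/2}\log 2s\big),$$
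and $S(bc_i,s)\ll(Ks)^{1/2}$. Multiplying out and summing over b and s, we find that the count is
$$r^{-3}X_u+O(E_u),\qquad E_u=K^{3/2}N^\varepsilon\big(N^2q^{-1/2}+q^{3/2}\big).\tag{2}$$
Here
$$X_u=\frac{N^3}q\sum_{s\mid q}s^{-3}\sum_{(b,s)=1}\prod_iS(bc_i,s)\ll \frac{K^{3/2}N^{3+\varepsilon}}q$$
is independent of r and w.

*Step 2: a complete character sum.* For a prime $p\nmid2qc_1\Delta$ we claim that
$$p^{-3}\sum_{x\bmod p}\Big(\frac{F(x)}p\Big)\ll p^{-1/2}.\tag{3}$$
Put $V=c_2x_2^2+c_3x_3^2-du^2$ and $V'=c_2'x_2^2+c_3'x_3^2$. As a quadratic polynomial in $x_1^2$, F has leading coefficient $c_1^2$ and discriminant
$$16du^2\big(c_1c_1'V+du^2c_1'^2-c_1^2V'\big).$$
The coefficient of $x_2^2$ in this discriminant is $16du^2c_1\Delta\not\equiv0\pmod p$. So the discriminant vanishes for at most 2p pairs $(x_2,x_3)$.

For every other pair the quadratic has a nonzero simple root. Then F has a simple root as a quartic in $x_1$, and Weil's bound applies. This proves (3).

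*Step 3: the square sieve.* Let $P=N^{1/14}$, and let $\mathcal P$ be the set of primes in $(P,2P]$ not dividing $2qc_1\Delta$. A nonzero integer of size $N^{O(1)}$ has $O(1)$ prime factors exceeding P. Hence $|\mathcal P|\gg P/\log P$, and
$$\mathcal N_u\ll\frac1{|\mathcal P|^2}\sum_{\substack{x\in[1,N]^3\\q\mid Q(x)}}\Big(\sum_{p\in\mathcal P}\Big(\frac{F(x)}p\Big)\Big)^2 .$$
Expand the square. For $p=p'$ use (2) with $r=1$. For $p\ne p'$ use (2) with $r=pp'$, the Chinese remainder theorem, and (3). This gives
$$\mathcal N_u\ll|X_u|P^{-1}\log P+P^6E_u .$$
Summing over $0<|u|<N$, we obtain
$$\sum_u\mathcal N_u\ll K^3N^\varepsilon\big(N^3P^{-1}+P^6N^{5/2}\big)\ll K^3N^{3-1/14+\varepsilon}.\qquad∎$$

## 5. The determinant variable

In Sections 5–7, f is a fixed smooth test function and $\delta=L/N\in[1/N,1]$.

Let $x\in\mathcal X_N$, and write $g=g(x)$, $a=a(x)$ and $a^\perp=(-a_2,a_1)$. Choose $b=b(x)\in\mathbb Z^2$ with $\det(a,b)=1$. Define $\xi_x\in\mathbb R$ by
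$$b=\xi_xa+a^\perp/|a|^2 .\tag{4}$$
Every $v\in\mathbb Z^2$ is uniquely $tb+ka$ with $t,k\in\mathbb Z$, and then $t=\det(a,v)$. We have
$$\alpha A(x)-v=(g\alpha-t\xi_x-k)a-t\,a^\perp/|a|^2 .$$
Define
$$\Phi_{x,t}(\alpha)=\sum_{\substack{v\in\mathbb Z^2\\\det(a,v)=t}}f\Big(\frac{\alpha A(x)-v}\delta\Big),\qquad f_x(\sigma,\tau)=\int_{\mathbb R}f\Big(\frac{sa-\tau a^\perp}{|a|}\Big)e(-\sigma s)\,ds .$$
The functions $f_x$ form a bounded set in the Schwartz space, and they vanish unless $|\tau|\ll1$. Poisson summation in k gives
$$\Phi_{x,t}(\alpha)=\frac\delta{|a|}\sum_{h\in\mathbb Z}f_x\Big(\frac{h\delta}{|a|},\frac t{\delta|a|}\Big)e(-ht\xi_x)\,e(hg\alpha).\tag{5}$$
Directly from the definition,
$$\int_0^1|\Phi_{x,t}|\ll\frac\delta{|a|},\qquad\text{and }\Phi_{x,t}=0\text{ unless }|t|\ll\delta|a|.\tag{6}$$

For $Y\ge N^{2-\kappa}$, a *$(g,Y)$-block* is a nonempty set $\mathcal Y\subset\mathcal X_N$ on which $g(x)=g$ and $Y<|a(x)|\le2Y$. For such a block, $gY\le2N^2$ and $g\le2N^\kappa$.

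**Lemma 7.** Let $\mathcal Y$ be a $(g,Y)$-block and let $1/2\le M\le N^{2\kappa}$. The number of quadruples $(m,m',x,y)$, with integers $m,m'\in(M,2M]$ and $x,y\in\mathcal Y$, such that
$$\|m\xi_x-m'\xi_y\|\le M/Y^2$$
is $O(MN^3g^{-5/4})$.

*Proof.* Let $a,b$ be the vectors attached to x, and $a',b'$ those attached to y. Write $m\xi_x-m'\xi_y=k+\theta$, with $k\in\mathbb Z$ and $|\theta|\le M/Y^2$. Define an integer matrix G on the basis $a,b$ of $\mathbb Z^2$ by
$$Ga=ma',\qquad Gb=m'b'+ka' .$$
Then $\det G=mm'$. By (4),
$$G\frac{a^\perp}{|a|^2}=Gb-\xi_xGa=m'\frac{a'^\perp}{|a'|^2}-\theta a' .$$
So G maps the orthonormal vectors $a/|a|$ and $a^\perp/|a|$ to vectors of length at most 4M and 8M respectively. Its entries are therefore at most 9M in absolute value. Since $g(x)=g(y)$, we also have $GA(x)=mA(y)$.

There are $O(M^5)$ choices for $(G,m)$, and they determine $m'$. By Lemma 6, the number of quadruples with x and y dissimilar is
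$$\ll M^8N^{3-1/14+\varepsilon}\ll MN^{3-1/14+14\kappa+\varepsilon}\ll MN^3g^{-5/4}.$$
The last step uses $14\kappa+5\kappa/4<1/14$.

Now suppose $y=\lambda\tilde x$, where $\tilde x$ is a permutation of x. Then $A(\tilde x)=\gamma A(x)$ for one of six fixed matrices $\gamma\in GL_2(\mathbb Z)$. Thus $g(y)=\lambda^2g(x)$, which gives $\lambda=1$ and $a'=\gamma a$. It follows that $(G-m\gamma)a=0$.

A nonzero integer matrix with entries $O(M)$ cannot annihilate a primitive vector of length greater than Y. Hence $G=m\gamma$, and taking determinants gives $m'=m$. There are $O(M|\mathcal Y|)$ such quadruples, and Lemma 5(i) completes the proof. ∎

## 6. The bilinear estimate

**Lemma 8.** Let $\mathcal Y$ be a $(g,Y)$-block, let $1/2\le M\le N^{2\kappa}$, and let $\lambda_m,\mu_r$ be complex numbers of modulus at most 1. For either fixed choice of sign, put
$$B(\alpha)=\sum_{x\in\mathcal Y}\ \sum_{M<m\le2M}\ \sum_{r\ge1}\lambda_m\mu_r\,\Phi_{x,\pm mr}(\alpha).$$
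Then
$$\operatorname{Var}B\ll\frac{\delta^3YN^3}{g^{5/4}M}\,\Theta .$$
Here $\Theta=N^\varepsilon$ in general, and $\Theta=1/\log N$ if μ is supported on rough numbers.

*Proof.* Put $H=Y/\delta$, $T=\delta Y$ and $Z=HT/M=Y^2/M$. Note that $T/M\ge N^{1-3\kappa}$. Let
$$W_x(\sigma,\tau)=\frac Y{|a(x)|}f_x\Big(\frac{\sigma Y}{|a(x)|},\pm\frac{\tau Y}{|a(x)|}\Big).$$
These functions form a bounded set in the Schwartz space and vanish for $|\tau|>C$, where C depends only on f. We may therefore restrict to $r\le CT/M$. By (5) and Parseval's identity, $\operatorname{Var}B=\sum_{h\ne0}|c_h|^2$, where
$$c_h=\frac1H\sum_{x,m,r}\lambda_m\mu_r\,W_x\Big(\frac hH,\frac{mr}T\Big)e(\mp hrm\xi_x).$$
By rapid decay, the terms $|h|>NH$ contribute $O(N^{-100})$, which is negligible.

We next separate variables. The functions
$$(\sigma,\rho)\mapsto(1+\sigma^2)\exp(\rho/4)\,W_x(\sigma,\exp\rho)$$
also form a bounded set in the Schwartz space. Fourier inversion gives, for $\tau>0$,
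$$W_x(\sigma,\tau)=\frac{\tau^{-1/4}}{1+\sigma^2}\iint V_x(u,w)\,e(u\sigma+w\log\tau)\,du\,dw,$$
with $V_x(u,w)\ll(1+|u|+|w|)^{-3}$ uniformly in x.

Insert this formula, write $mr/T=(m/M)(rM/T)$, and apply Minkowski's inequality. We obtain
$$\sum_{0<|h|\le NH}|c_h|^2\ll\frac1{H^2}\sup_U\sum_{0<|h|\le NH}\Big(1+\frac{h^2}{H^2}\Big)^{-2}\Big(\sum_{r\le CT/M}|\mu_r|\Big(\frac{rM}T\Big)^{-1/4}|U(hr)|\Big)^2.\tag{7}$$
The supremum is over all sums of the form
$$U(n)=\sum_{x\in\mathcal Y}\sum_{M<m\le2M}\gamma_{m,x}\,e(nm\xi_x),\qquad|\gamma_{m,x}|\le1 .$$

Apply Cauchy's inequality to the sum over r, and collect terms according to $n=hr$. We have $0<|n|\le N^6$ and $|h|/H\ge|n|/(CZ)$. Put
$$S=\sum_{r\le CT/M}|\mu_r|^2\Big(\frac{rM}T\Big)^{-1/2},\qquad D=\max_{1\le n\le N^6}\#\{r\mid n:\mu_r\ne0\}.$$
By (F4) and Lemma 7, the right side of (7) is
$$\ll\frac{SD}{H^2}\sup_U\sum_n\Big(1+\frac{n^2}{Z^2}\Big)^{-2}|U(n)|^2\ll\frac{SD}{H^2}\cdot Z\cdot MN^3g^{-5/4}=SD\,\delta^2N^3g^{-5/4}.$$

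In general, $S\ll T/M$ and $D\ll N^\varepsilon$. If μ is supported on rough numbers, then $D\ll1$, because an integer up to $N^6$ has $O(1)$ prime factors exceeding z, counted with multiplicity. In that case (F2) and partial summation also give
$$S\ll(T/M)^{1/2}+\frac T{M\log z}\ll\frac T{M\log N}.$$
In both cases $SD\ll\Theta\,\delta Y/M$, which proves the lemma. ∎

## 7. The main decomposition

Let $\mathcal X\subset\mathcal X_N$ be arbitrary, and put
$$R(\alpha)=\frac1{N^3\delta^2}\sum_{x\in\mathcal X}\sum_{t\in\mathbb Z}\Phi_{x,t}(\alpha).$$
For $\mathcal X=\mathcal X_N$ this is $R_N(f,\alpha;L)$.

For $t\ne0$ let $s(t)$ be the largest divisor of t composed of primes $\le z$. Given $1/2\le M_0\le N^{\kappa/2}$, write $R=R^{(0)}+R^{(1)}+R^{(2)}$, where

- $R^{(0)}$ contains the terms with $t=0$ or $|a(x)|\le N^{2-\kappa}$;
- $R^{(1)}$ contains the remaining terms with $s(t)\le M_0$;
- $R^{(2)}$ contains the remaining terms with $s(t)>M_0$.

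If $M_0=1/2$, then $R^{(1)}=0$.

**Proposition 9.** Uniformly in $\mathcal X$, $M_0$ and $1\le L\le N$,
$$\int_0^1R=\frac{|\mathcal X|}{N^3}\int f+O(N^{-1/7}),\tag{8}$$
$$\int_0^1|R^{(0)}|\ll N^{-\kappa/4},\tag{9}$$
$$\int_0^1|R^{(1)}|\ll\frac{|\mathcal X|}{N^3}\,\frac{\log2M_0}{\log N},\tag{10}$$
$$\operatorname{Var}R^{(2)}\ll\frac1{LM_0\log N}.\tag{11}$$

*Proof.* The functions $f_x(0,\cdot)$ have uniformly bounded variation and integral $\int f$. By (5) and comparison of a Riemann sum with its integral,
$$\sum_t\int_0^1\Phi_{x,t}=\frac\delta{|a|}\sum_tf_x\Big(0,\frac t{\delta|a|}\Big)=\delta^2\int f+O\Big(\frac\delta{|a|}\Big).$$
Lemma 5(iii) and $\delta\ge1/N$ give
$$\frac1{N^3\delta^2}\sum_x\frac\delta{|a(x)|}\ll N^{-1/6+\varepsilon}.$$
This proves (8). By (6), it also bounds the contribution of $t=0$ to (9).

For each x, (6) gives $\sum_{t\ne0}\int_0^1|\Phi_{x,t}|\ll\delta^2$. Together with Lemma 5(ii), this proves (9).

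If $|a(x)|>N^{2-\kappa}$, then $\Lambda=\delta|a(x)|>N^{1-\kappa}$. By (F2), the number of t with $0<|t|\ll\Lambda$ and $s(t)\le M_0$ is
$$\ll\sum_{m\le M_0}\Big(1+\frac\Lambda{m\log z}\Big)\ll\Lambda\frac{\log2M_0}{\log N}.$$
With (6), this proves (10).

For (11), partition the relevant triples into $(g,Y)$-blocks with $Y=2^jN^{2-\kappa}$, $j\ge0$. Fix a block and the sign of t, and put
$$\mathcal V=\delta^3YN^3g^{-5/4}.$$
We estimate the corresponding sum of the $\Phi_{x,t}$ in two ranges, using the triangle inequality for the seminorm $\operatorname{Var}^{1/2}$.

*The range $M_0<s(t)\le z$.* These $|t|$ are exactly the products mr with $M_0<m\le z$ and r rough, and the representation is unique. Apply the second case of Lemma 8 with $M=2^iM_0$, and sum over i. The contribution to $\operatorname{Var}^{1/2}$ is
$$\ll\big(\mathcal V/(M_0\log N)\big)^{1/2}.$$

*The range $s(t)>z$.* List the prime factors of $|t|$ in nondecreasing order, and let m be the first partial product exceeding z. Writing $P^+(m)$ for the largest prime factor of m, we have
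$$m>z,\qquad P^+(m)\le z,\qquad m/P^+(m)\le z.$$
In particular $m\le z^2$. The map $|t|\mapsto(m,|t|/m)$ is a bijection onto the pairs $(m,r)$ such that m satisfies these conditions and r has no prime factor less than $P^+(m)$.

Let $p(r)$ be the minimum of z and the least prime factor of r, with $p(1)=z$. The indicator of the condition linking r to m is
$$\int_0^1\Big(\sum_{j=0}^ze(-j\theta)\Big)e(\theta p(r))\,e(-\theta P^+(m))\,d\theta .$$
The sum in parentheses has $L^1$ norm $O(\log N)$. For each θ, apply the first case of Lemma 8 with $M=2^iz<z^2$. By Minkowski's inequality, the contribution to $\operatorname{Var}^{1/2}$ is $\ll(\mathcal VN^\varepsilon/z)^{1/2}$. Since $M_0\le N^{\kappa/2}$, this is smaller than the bound in the first range.

Finally, sum over the blocks, using $Y\le2N^2/g$:
$$(\operatorname{Var}R^{(2)})^{1/2}\ll\frac1{N^3\delta^2}\sum_g\sum_Y\Big(\frac{\delta^3YN^3}{g^{5/4}M_0\log N}\Big)^{1/2}\ll\frac1{(N\delta M_0\log N)^{1/2}}\sum_{g\ge1}g^{-9/8}.$$
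The series converges and $N\delta=L$. This proves (11). ∎

## 8. Proof of Theorem 1

### Smooth test functions

Take $\mathcal X=\mathcal X_N$, so that $|\mathcal X|=N^3+O(N^2)$. By (8),
$$R-\int f=\sum_{i=0}^2\Big(R^{(i)}-\int_0^1R^{(i)}\Big)+O(N^{-1/7}).$$
With $L=1$ and $M_0=\log N$, Proposition 9 gives the bound $O(\log\log N/\log N)$ in (a).

With $M_0=1/2$, the inequalities of Markov and Chebyshev give, for each $\eta>0$,
$$\operatorname{meas}\Big\{\alpha\in[0,1]:\Big|R_N(f,\alpha;L)-\int f\Big|>\eta\Big\}\ll_\eta\frac1{L\log N}+N^{-\kappa/4}.\tag{12}$$

If $f\ge0$, take $L=1$ and $M_0=\log N$ again. Then $R\ge R^{(2)}$ pointwise, and $\int_0^1R^{(2)}\to\int f$ by (8)–(10). Hence (11) gives
$$\operatorname{meas}\Big\{\alpha\in[0,1]:R_N(f,\alpha)<\int f-\eta\Big\}\ll_\eta\frac1{(\log N)^2}.\tag{13}$$

### Approximation

By linearity it suffices to treat test functions $f\ge0$. Fix a countable family $\mathcal F$ of nonnegative smooth test functions with the following property. For every test function $f\ge0$ and every $\eta\in(0,1)$, there are $f^\pm\in\mathcal F$ and $0<\rho<1$ with
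$$f^-(y)\le f(y')\le f^+(y)\quad\text{whenever }|y-y'|\le\rho,\qquad\int(f^+-f^-)<\eta .\tag{14}$$
Such a family is obtained by smoothing rational step functions, after slightly shrinking or enlarging their rectangles. Part (a) for general f follows at once.

For rational $\theta\in(1,2)$ let $\mathcal G_\theta=\{\lfloor\theta^j\rfloor:j\ge0\}$. Given a large N and $1\le L\le N$, let $N'\le N<N''$ be consecutive elements of $\mathcal G_\theta$. Let $L'$ be the largest integral power of θ not exceeding $\min(L,N')$. Then $N''/N'\le\theta^2$ and $1\le L/L'\le\theta^3$. If θ is close enough to 1, then (14) and the inclusions $\mathcal X_{N'}\subset\mathcal X_N\subset\mathcal X_{N''}$ give, for all α,
$$(1-\eta)R_{N'}(f^-,\alpha;L')\le R_N(f,\alpha;L)\le(1+\eta)R_{N''}(f^+,\alpha;L').\tag{15}$$
If $L=1$, then $L'=1$. It is therefore enough to control functions in $\mathcal F$ along the countably many sequences $\mathcal G_\theta$.

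### Part (d)

Sum (12) over large $N\in\mathcal G_\theta$, and over the powers L of θ with $\frac1{10}(\log\log N)^{1+\varepsilon}\le L\le N$. The total is
$$\ll 1+\sum_{j\ge2}\frac1{j(\log j)^{1+\varepsilon}}<\infty .$$
Apply the Borel–Cantelli lemma for all functions in $\mathcal F$ and all rational θ, η, ε. Then (15) gives (d).

### Part (b)

Enumerate the pairs $(F,\theta)$ with $F\in\mathcal F$ and $\theta\in\mathbb Q\cap(1,2)$. Let $\mathcal B_{i,j}$ be the set of $\alpha\in[0,1]$ such that
$$\Big|R_N(F,\alpha)-\int F\Big|>1/i$$
for one of the first i pairs and some $N\in\mathcal G_\theta\cap[2^{j-2},2^{j+3}]$. By (12), there are constants $C_i$ with $\operatorname{meas}\mathcal B_{i,j}\le C_i/j$.

Choose $i(j)\to\infty$ so slowly that $C_{i(j)}\le\log\log j$ for large j, and put $\mathcal B_j=\mathcal B_{i(j),j}$. For every $\varepsilon>0$, the function
$$\sum_{j\ge2}\frac{\mathbf 1_{\mathcal B_j}(\alpha)}{(\log j)^{1+\varepsilon}}$$
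has finite integral, so it is finite almost everywhere. Thus, for almost every α and all $\varepsilon>0$,
$$\#\{j\le J:\alpha\in\mathcal B_j\}\ll_{\alpha,\varepsilon}(\log J)^{1+\varepsilon}.$$

Let $\mathcal E_\alpha$ be the set of integers in the intervals $[2^j,2^{j+1})$ with $\alpha\in\mathcal B_j$. As $N\to\infty$ outside $\mathcal E_\alpha$, we have $R_{N'}(f^-,\alpha)\to\int f^-$ and $R_{N''}(f^+,\alpha)\to\int f^+$. Now (15) proves (b).

### Part (c)

The bound (13) is summable over each $\mathcal G_\theta$. The Borel–Cantelli lemma and (15) give $\liminf R_N(f,\alpha)\ge\int f$ for almost every α and all $f\ge0$. Equality follows from (b). ∎

## 9. Proofs of the corollaries

**Corollary 2.** Let α be irrational. Let $Z_n$ count the points in the arc $(\alpha n^2,\alpha n^2+s/N]$. As in [KR, Appendix A], we use
$$Z_n-\tfrac12Z_n(Z_n-1)\le\mathbf 1_{Z_n\ge1}\le Z_n .$$
The average of the middle term over $n\le N$ is $G_N(s)$. By the pair correlation theorem of [RS], the average of $Z_n$ tends to s for almost every α.

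The average of $Z_n(Z_n-1)$ equals $R_N(f,\alpha)$, where f is the indicator of $(0,s]\times[-s,0)$. By Theorem 1(b), it tends to $s^2$ outside $\mathcal E_\alpha$. ∎

**Corollary 3.** Assume $f\ge0$, and choose $f^\pm$ and ρ as in (14). Let $q\ge N^3$ and $0\le\alpha-b/q\le\rho/(2q)$. Then $N|\alpha-b/q|\,|A(x)|\le\rho$, so
$$R_N(f^-,\alpha)\le R_N(f,b/q)\le R_N(f^+,\alpha).$$
Integrating over these q disjoint intervals gives
$$\frac1q\sum_{b\bmod q}\Big|R_N(f,b/q)-\int f\Big|\le\eta+\frac2\rho\sum_\pm\int_0^1\Big|R_N(f^\pm,\alpha)-\int f^\pm\Big|\,d\alpha .$$
Apply Theorem 1(a), and then let $\eta\to0$. ∎

**Corollary 4.** By (14) we may assume that f is smooth. Take $\mathcal X=\mathcal X_N\cap S_N^3$ and $L=N/|S_N|=N^{o(1)}$. The triple correlation in question is
$$\frac1{|S_N|}\sum_{x\in\mathcal X}\sum_{v\in\mathbb Z^2}f\big(|S_N|(\alpha A(x)-v)\big)=L^3R(\alpha),$$
and $L^3|\mathcal X|/N^3\to1$. Apply Proposition 9 with $M_0=L^6\log N=N^{o(1)}$. It gives
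$$\int_0^1\Big|L^3R-\int f\Big|\ll o(1)+L^3N^{-\kappa/4}+\frac{\log2M_0}{\log N}+\frac{L^3}{(M_0\log N)^{1/2}}=o(1).\qquad∎$$
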